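\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}^2}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{{\rm vol}}
\newcommand{\id}{{\rm id}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\cf}{{\it cf.}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Contractibility of the space of Anosov Finsler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of reversible Finsler metrics with Anosov geodesic flow on a closed surface of negative Euler characteristic is contractible in the smooth topology.
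Hence every Anosov Riemannian metric can be deformed to a hyperbolic one through Anosov Finsler metrics.
The deformation is obtained by applying the hyperbolic curvature flow to all the geodesics at once, and by smoothing geodesic currents with a Gaussian kernel.
On orientable surfaces, we also show that the Anosov Finsler metrics with a given marked length spectrum form a path-connected set, and we determine which contact Anosov flows on the unit tangent bundle are geodesic flows.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{Anosov metric} on a closed surface~$M$ is a Riemannian or Finsler metric whose geodesic flow is an Anosov flow.
Finsler metrics are always assumed to be smooth, reversible and quadratically convex, and spaces of metrics carry the $C^\infty$-topology.
Negatively curved metrics are Anosov, but they are far from being the only examples.
An Anosov surface may have regions of positive curvature, \cf~\cite{Gu}, and may even embed isometrically in~$\R^3$, \cf~\cite{DP}.
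In fact, the Anosov Riemannian metrics form the $C^2$-interior of the set of metrics without conjugate points, \cf~\cite{Ru}.

\medskip

Negative curvature is a convex condition on the logarithm of a conformal factor, so the negatively curved Riemannian metrics on~$M$ form a contractible space.
The Anosov condition is not a pointwise one, and leads to the following question.

\medskip

\noindent \emph{Is the space of Anosov metrics on a closed surface connected? What is its homotopy type?}

\medskip

For Riemannian metrics, this problem is open.
Guglielmo and Ruggiero~\cite{GR} connect to negative curvature some metrics without focal points whose positive curvature is confined to small disks far apart from each other.
They also report evidence that the Ricci flow can create conjugate points.
More is known if one forgets the metric and only keeps the flow.
Gu and Shi~\cite{GS} proved that two transitive Anosov flows on a three-manifold are joined by a path of Anosov flows if there is an orbit equivalence between them homotopic to the identity; see also~\cite{FG} and~\cite{BM}.
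Such a path has no reason to consist of geodesic flows.

\medskip

We answer the question completely for Finsler metrics.
To our knowledge, even the connectedness is new.

\begin{theorem} \label{theo:main}
Let $M$ be a closed surface of negative Euler characteristic.
The space of Anosov Finsler metrics on~$M$ is contractible.
It strongly deformation retracts to any given hyperbolic metric.
\end{theorem}

The following consequence requires no assumption on curvature or focal points.

\begin{corollary}
Every Anosov Riemannian metric on~$M$ is joined to a hyperbolic metric by a path of Anosov Finsler metrics.
Thus, the geodesic flows of any two Anosov metrics are homotopic through contact Anosov flows.
\end{corollary}

The proof has two further applications.
An Anosov Riemannian surface is determined by its marked length spectrum, \cf~\cite{GLP}, whereas every Finsler metric has an infinite-dimensional family of deformations preserving it, \cf~\cite{CS}.
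We show that such deformations account for all the lack of rigidity.

\begin{theorem} \label{theo:iso}
On a closed orientable surface, two Anosov Finsler metrics with the same marked length spectrum are joined by a path of Anosov Finsler metrics with this marked length spectrum.
\end{theorem}

By a theorem of Ghys~\cite{Gh}, every Anosov flow on the unit tangent bundle of~$M$ is topologically orbit equivalent to a geodesic flow.
For contact flows, we decide when there is a smooth conjugacy.

\begin{theorem} \label{theo:real}
Let $M$ be a closed orientable surface of genus at least two.
A smooth contact Anosov flow on its unit tangent bundle is smoothly conjugate to the geodesic flow of a Finsler metric on~$M$ if and only if closed orbits representing inverse conjugacy classes of~$\pi_1(M)$ have equal periods.
\end{theorem}

Our starting point is the method used by Sabourau~\cite{Sa} for Zoll Finsler projective planes, see also~\cite{Hs}.
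One applies the curvature flow of a fixed background metric to all the geodesics, shows by a parabolic argument on Jacobi fields that the resulting curves still foliate the unit tangent bundle, and recovers a metric from the Crofton formula, following~\cite{AB}.
Nakhl\'e and Sabourau~\cite{NS} applied this method to Finsler two-tori whose geodesic flow is conjugate to a flat one, and obtained a retraction for the topology of uniform convergence.

\medskip

In higher genus, one cannot simply let the time go to infinity.
The geodesics converge to those of the hyperbolic metric~$g_0$, but the measure they carry is in general singular with respect to the Liouville measure of~$g_0$.
We proceed in three steps instead.
First, we show that the curvature flow exists for all time and that, after a \emph{finite} time, it brings the equation of the geodesics into a convex set~$\CC$ of Anosov equations, \cf~Sections~\ref{sec:flow} and~\ref{sec:jacobi}.
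Second, we join this equation linearly to that of~$g_0$.
The intermediate flows need not preserve any volume, but they preserve a singular measure with a local product structure.
Third, we smooth these measured flows with a Gaussian kernel, \cf~Section~\ref{sec:smooth}.
This multiplies the generator of the linearized flow by a covariance matrix, and the hyperbolicity survives.
Smoothing a Crofton measure is an idea of Pogorelov~\cite{Po}, and volume-preserving Anosov flows were built from singular measures, in a different way, by Asaoka~\cite{As}.

\medskip

Our paths leave the class of Riemannian metrics, so the Riemannian question remains open.
We do not treat non-reversible metrics either, since Proposition~\ref{prop:crofton} relies on reversibility.

\section{Preliminaries}

In this section, we describe Finsler metrics as second-order equations with an invariant measure and introduce the convex set~$\CC$.
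We assume that $M$ is oriented; see Remark~\ref{rem:nonor} for the other case.

\medskip

Fix a hyperbolic metric~$g_0$ on~$M$, with unit tangent bundle $\pi:S \to M$, and let $\iota(v)=-v$.
Denote by $X_0$ the geodesic vector field, by $V$ the generator of the rotations of the fibers, and let $H=[V,X_0]$.
Then $[V,H]=-X_0$ and $[X_0,H]=-V$.
The involution~$\iota$ is isotopic to the identity and takes $(X_0,H,V)$ to~$(-X_0,-H,V)$.
Let $(\alpha,\beta,\omega)$ be the dual coframe and $\vol=\alpha \wedge d\alpha = \alpha \wedge \omega \wedge \beta$.

We refer to~\cite{FH} for structural stability, bounded distortion and the Liv\v{s}ic theorem.
The weak foliations of a smooth Anosov flow on~$S$ are~$C^1$, \cf~\cite{Ha}.
A nonsingular vector field~$Z$ on~$S$ is Anosov if and only if its linearized flow on~$TS/\R Z$ is hyperbolic.
This holds as soon as $TS/\R Z$ carries an indefinite quadratic form whose derivative along the flow is positive definite, \cf~\cite[\S5]{Wo}.

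\begin{definition}
A \emph{thermostat} is a vector field $X_\lambda=X_0+\lambda V$, where $\lambda \in C^\infty(S)$.
Its orbits are the tangent lifts of the curves with geodesic curvature~$\lambda$.
It is \emph{reversible} if $\lambda \circ \iota=-\lambda$.
Define
\[
k_\lambda = 1+H\lambda-\lambda^2 \qquad \text{and} \qquad \CC=\{ \lambda \in C^\infty(S) \mid k_\lambda>0 \}.
\]
\end{definition}

Let $X=X_\lambda$.
We have $[X,V]=-H-(V\lambda)V$ and $[X,H]=-\lambda X-k_\lambda V$.
Thus, for every function~$r$,
\begin{equation} \label{eq:bracket}
[X,H+rV] \equiv -r(H+rV) + \big(Xr+r^2-(V\lambda)r-k_\lambda \big) V \mod X.
\end{equation}
The orbits of the linearized flow on~$TS/\R X$ are the fields $JH+J'V$ with $J''=(V\lambda)J'+k_\lambda J$.
Their slopes $r=J'/J$ satisfy
\begin{equation} \label{eq:riccati}
r'=k_\lambda+(V\lambda)r-r^2.
\end{equation}
The following lemma is a variant of well-known criteria, \cf~\cite{MP}.

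\begin{lemma} \label{lem:C}
The set~$\CC$ is convex and contains~$0$.
For $\lambda \in \CC$, the thermostat~$X_\lambda$ is Anosov.
Its weak unstable and stable bundles are spanned by~$X_\lambda$ and $H+r_\pm V$, where $r_+>0>r_-$ are continuous on~$\CC \times S$.
\end{lemma}

\begin{proof}
The function~$k_\lambda$ is concave in~$\lambda$ and $k_0=1$.
For small $\delta>0$, the right-hand side of~\eqref{eq:riccati} is positive if $|r| \leq \delta$ and negative if $|r| \geq 1/\delta$.
Hence the cone $\{\delta \leq r \leq 1/\delta\}$ is strictly forward invariant, and $|J|$ grows in it at rate at least~$\delta$.
The same holds in backward time for $\{\delta \leq -r \leq 1/\delta\}$.
We conclude by the cone criterion.
\end{proof}

Let $\lambda \in \CC$.
Structural stability along the segment from~$\lambda$ to~$0$ gives an orbit equivalence from~$X_\lambda$ to~$X_0$ homotopic to the identity.
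It matches each curve of~$X_\lambda$, lifted to~$\HH$, with the geodesic having the same endpoints at infinity.
We identify the orbit spaces of all these thermostats in this way.

\begin{definition}
A \emph{geodesic current} is an $\iota$-invariant transverse invariant measure for~$X_0$.
For every reversible~$X_\lambda$ with $\lambda \in \CC$, a current defines an $\iota$-invariant transverse invariant measure for~$X_\lambda$, and conversely.
This correspondence is weakly continuous in~$\lambda$ and in the measure, since nearby Anosov flows are equivalent through homeomorphisms close to the identity.
\end{definition}

By restriction to~$S$, a Finsler metric is a positive $\iota$-invariant function~$F$ with $F+V^2F>0$.
Its geodesic flow is the Reeb flow of the Hilbert form $\alpha_F=F\alpha+(VF)\beta$.
We will use the Crofton formula in the following form, \cf~\cite{AB}.

\begin{proposition} \label{prop:crofton}
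The map $F \mapsto d\alpha_F$ is a homeomorphism from the space of Finsler metrics onto the space of closed two-forms $\Omega=m \, i_{X_\lambda}\vol$ with $m>0$ and $\iota^*\Omega=-\Omega$.
The geodesic flow of~$F$ is a time change of the reversible thermostat~$X_\lambda$.
\end{proposition}

\begin{proof}
A two-form can be written as $m \, i_{X_\lambda}\vol$ for some~$\lambda$ if and only if its contraction with~$V$ is~$m\beta$.
We have $i_V d\alpha_F=(F+V^2F)\beta$ and $\iota^*\alpha_F=-\alpha_F$, so $d\alpha_F$ has the required form.
Conversely, given~$\Omega$, the function~$m$ is $\iota$-invariant, and
\[
F(v)=\frac{1}{4}\int_0^{2\pi} m(e^{i\theta}v) \, |\sin \theta| \, d\theta
\]
is the only $\iota$-invariant solution of $F+V^2F=m$.
The form $d\alpha_F-\Omega$ is closed and annihilates~$V$, so it is pulled back from~$M$.
It is therefore both even and odd under~$\iota$, and vanishes.
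\end{proof}

\section{Curvature flow on the orbits of an Anosov flow} \label{sec:flow}

In this section, we evolve all the orbits of an Anosov flow by the curvature flow of~$g_0$.
Grayson's theorem~\cite{Gr} does not suffice, since the curves are not compact and we need uniform estimates.

\begin{definition}
Let $X$ be a smooth Anosov vector field on~$S$ with flow~$\varphi_t$.
A smooth map $f:S \to M$ is \emph{transverse} if it immerses every weak stable and weak unstable leaf, and if its \emph{tangent map}
\[
\Psi=\frac{df(X)}{|df(X)|}:S \to S
\]
is homotopic to the identity.
The \emph{curves} of~$f$ are the lifts to~$\HH$ of the curves $t \mapsto f(\varphi_t z)$.
We denote by $\nn$ and~$\kappa$ their unit normal and their curvature, and by a prime the derivative with respect to arclength.
\end{definition}

The weak bundles of an Anosov Finsler metric are transverse to the fibers of~$\pi$, \cf~\cite{PP}.
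Thus, $\pi$ is a transverse map for its geodesic flow, with $\Psi=\id$.

\medskip

In this section and the next one, the pair~$(X,f)$ may vary continuously with a parameter in a compact space.
All the constants and limits are uniform in this parameter.

\begin{theorem} \label{theo:flow}
Let $f$ be a transverse map.
There is a unique smooth family $f_s:S \to M$, $s \in [0,\infty)$, with $f_0=f$ and $\partial_s f_s=\kappa \nn$.
It depends continuously on~$(X,f)$.
Moreover, $\kappa$, $\kappa'$ and~$\kappa''$ tend to zero uniformly and exponentially fast as $s \to \infty$.
\end{theorem}

\begin{proof}
\emph{Step 1: Short time.}
Rescale~$X$ so that $|df(X)|=1$ and write the evolving curves as normal graphs over the initial ones.
The graph function $u(z;t,s)$ solves a quasilinear parabolic equation
\[
u_s=\mathcal{F}(\varphi_t z,u,u_t,u_{tt}), \qquad u(z;t,0)=0, \qquad t \in \R,
\]
which involves~$\varphi_t z$ only through the initial $\kappa$ and~$\kappa'$.
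By the standard theory~\cite{LSU}, it has a unique solution which is bounded along with its derivatives in~$(t,s)$.
The existence time only depends on bounds for~$\kappa$ and its derivatives along the curves.
The difference quotients of~$u$ in~$z$ solve linear uniformly parabolic equations with bounded coefficients and a source term $O(e^{C|t|})$.
By the maximum principle and the Schauder estimates, they and their derivatives in~$(t,s)$ grow at most exponentially in~$t$.
By induction, so do the difference quotients of higher order.
Hence $u$ is smooth in~$z$.
By uniqueness, $u(z;t,s)=u(\varphi_t z;0,s)$, and a reparametrization along the orbits yields~$f_s$.
The same bounds and the uniqueness give the continuity in~$(X,f)$.

A bound on~$\kappa$ implies bounds on all its derivatives along the curves by interior estimates.
Hence the flow can be continued as long as $\kappa$ is bounded.
Note that $\partial_s \, d\ell=-\kappa^2 d\ell$, where $d\ell$ is the length element.

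\medskip

\emph{Step 2: Confinement.}
For an arc of one of the curves, denote by~$\ell$ its length and by~$d$ the distance between its endpoints.
The map~$f$ lifts to a bi-Lipschitz diffeomorphism from the universal cover of each weak stable leaf onto~$\HH$, since this cover is complete.
On the leaf, the one-form equal to~$1$ on~$X$ and to~$0$ on the strong stable direction is closed and bounded.
It follows that $d \geq 2\theta_0 \ell$ at $s=0$, for some $\theta_0 \in (0,\frac{1}{2})$.

By the Morse lemma, each initial curve lies at uniformly bounded distance from a geodesic.
In Fermi coordinates along this geodesic, the metric is $\cosh^2 \! y \, dx^2+dy^2$.
The Hessian of $\sigma=\sinh y$ is~$\sigma g_0$, so $\sigma_s=\sigma''-\sigma$ along the flow.
By the maximum principle,
\begin{equation} \label{eq:strip}
|y| \leq w(s):=Ce^{-s}.
\end{equation}

We claim that there are absolute constants $w_0,c_0>0$ such that every arc in a strip $\{|y| \leq w\}$ with $w \leq w_0$ satisfies
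\begin{equation} \label{eq:fold}
d \leq \ell/2 \quad \Longrightarrow \quad \int \kappa^2 \, d\ell \geq c_0/w.
\end{equation}
Indeed, the angle~$\phi$ between the arc and~$\partial_x$ satisfies $y'=\sin \phi$ and $|\phi'| \leq |\kappa|+w$.
Suppose that $\int \kappa^2 < c_0/w$, with $c_0$ and $w_0$ small.
Then $\phi$ varies by less than~$\frac{1}{10}$ on every subarc of length at most~$10w$.
If $\ell \geq 10w$, this forces $|\sin \phi|<\frac{1}{2}$ everywhere, since otherwise $y$ would vary by at least~$4w$.
Thus, whatever~$\ell$ is, the angle~$\phi$ stays in an interval of length~$\frac{\pi}{3}$.
As the strip is convex and almost Euclidean, we get $d>\ell/2$.

\medskip

\emph{Step 3: Chord-arc bound.}
We show that $d \geq \theta_\infty \ell$ at all times for some $\theta_\infty>0$, by adapting Huisken's two-point argument~\cite{H2}.
Let $\theta(s)$ solve $\theta_s=-\nu\theta$ with $\theta(0)=\theta_0$, where $\nu(s) \geq 0$ is a step function chosen below.
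On compact time intervals, $d-\theta\ell$ is positive for very short arcs.
It is also positive for very long arcs, since points move a bounded distance and $\ell$ does not increase.
Thus, if it does not remain positive, there is a first time at which it vanishes on some nontrivial arc.

This arc minimizes $d-\theta\ell$, so its two end tangents have component~$\theta$ along the chord.
Move its endpoints along the curve with speeds~$\pm 1$, with signs such that the velocities have the same component normal to the chord.
The second derivative of~$\ell$ is zero.
By the second variation formula in~$\HH$, that of~$d$ is $d_s+2(1-\theta^2)\tanh(d/2)$, which is therefore nonnegative.
Hence, for the left derivative in time,
\begin{equation} \label{eq:touch}
0 \geq \partial_s(d-\theta\ell) \geq -2\tanh(d/2)+\nu d+\theta \int \kappa^2 \, d\ell.
\end{equation}
We now choose~$\nu$ so that \eqref{eq:touch} is impossible.
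Take $\nu=2$ up to a time~$s_0$ with $w(s_0) \leq w_0$.
After that time, the last term of~\eqref{eq:touch} is at least $q(s)=c_0\theta(s)/w(s)$ by~\eqref{eq:fold}.
Take then a constant $\nu \in (\frac{1}{2},1)$ with $4(1-\nu)<q(s_0)$, so that $\nu d+q(s_0)>2\tanh(d/2)$ for every $d>0$.
Since $\nu<1$, the function~$q$ increases exponentially.
Once $q \geq 2$, take $\nu=0$.
The final value of~$\theta$ is the desired~$\theta_\infty$.

\medskip

\emph{Step 4: Curvature bound.}
Suppose that $\kappa$ is unbounded on the maximal time interval.
Rescale at a sequence of points where $|\kappa|$ tends to infinity and is maximal among all earlier times.
In the limit, we obtain a curvature flow of complete curves in~$\R^2$, defined for $s \leq 0$, with $|\kappa| \leq 1$, $d \geq \theta_\infty \ell$, and $|\kappa|=1$ at the origin at time~$0$.
These curves have length at most $2R/\theta_\infty$ in any ball of radius~$R$.
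Hence the Gaussian length
\[
\Theta(s)=\int (4\pi|s|)^{-1/2} e^{-|\xi|^2/4|s|} \, d\ell, \qquad \xi \in \R^2,
\]
is bounded.
It tends to~$1$ as $s \to 0$ and is nonincreasing by Huisken's monotonicity formula~\cite{H1}.
By the same formula, there are times $s_j \to -\infty$ such that the curves rescaled by~$|s_j|^{-1/2}$ satisfy
\[
\int \big(\kappa+\tfrac{1}{2}\langle \xi,\nn \rangle \big)^2 e^{-|\xi|^2/4} \, d\ell \to 0.
\]
They meet a fixed ball since $\Theta \geq 1$.
Parametrized by arclength, they subconverge in~$C^1_{\rm loc}$ to a complete curve with $\kappa=-\frac{1}{2}\langle \xi,\nn \rangle$ and $d \geq \theta_\infty \ell$.
On such a curve, $\kappa e^{-|\xi|^2/4}$ is constant, $|\kappa| \leq |\xi|/2$ and $\xi$ is unbounded.
So the curve is a line through the origin.
By dominated convergence, $\Theta(s_j) \to 1$, and $\Theta$ is constant.
The flow is then self-similar, and its curves are lines by the same argument.
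This contradicts $|\kappa|=1$ at the origin.

Thus the flow exists for all time, and all the derivatives of~$\kappa$, hence of~$y$, along the curves are uniformly bounded.
By interpolation with~\eqref{eq:strip}, the derivatives of~$y$ decay exponentially.
So do $\kappa$ and its derivatives.
\end{proof}

\section{Jacobi fields along the curvature flow} \label{sec:jacobi}

We now show that the evolved curves are the orbits of a thermostat which eventually lies in~$\CC$.
Denote by~$\Psi_s$ the tangent map of~$f_s$.
When it is a diffeomorphism, it takes~$X$ to a positive multiple of the thermostat defined by $\lambda_s=\kappa \circ \Psi_s^{-1}$.

\begin{theorem} \label{theo:jacobi}
Let $f$ be a transverse map.
\begin{enumerate}
\item If $\Psi_0$ is a diffeomorphism, then so is $\Psi_s$ for every $s \geq 0$.
\item In all cases, for $s$ large enough, $\Psi_s$ is a diffeomorphism and $\lambda_s \in \CC$.
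\end{enumerate}
\end{theorem}

\begin{proof}
For $\zeta \in T_zS$, let $J(t,s)=\langle df_s(d\varphi_t \zeta),\nn \rangle$ be the corresponding normal variation of the curves.
Linearizing the flow gives
\[
J_s=J''+(\kappa^2-1)J.
\]
Take $\zeta$ in the strong unstable or stable direction.
By transversality, we may assume that $J>0$ at $s=0$.
As $J$ grows at most exponentially in~$t$, it remains positive by the maximum principle.
The ratios~$J'/J$ thus define two functions $r_+$ (unstable) and $r_-$ (stable) on $S \times [0,\infty)$.
They are continuous, as are their derivatives in~$s$ and along the orbits.
Since $(u')_s=(u_s)'+\kappa^2u'$ for every function~$u$, the functions $g=\log J$, $r=g'$ and $P=r'$ satisfy
\begin{align}
g_s &= g''+(g')^2+\kappa^2-1, \label{eq:g} \\
r_s &= r''+2rr'+\kappa^2r+(\kappa^2)', \label{eq:r} \\
P_s &= P''+2rP'+2P^2+2\kappa^2P+(\kappa^2)'r+(\kappa^2)''. \label{eq:P}
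\end{align}
We apply the maximum principle on the compact manifold~$S$, noting that an extremum on~$S$ is an extremum along its orbit.

Modulo $d\Psi_s(X)$, we have $d\Psi_s(\zeta) \equiv JH+J'V$.
Hence $\Psi_s$ is a local diffeomorphism if and only if $W=r_+-r_-$ does not vanish.
It is then a covering homotopic to the identity, so a diffeomorphism.
By~\eqref{eq:r},
\[
W_s=W''+\big((r_++r_-)W\big)'+\kappa^2W.
\]
If $W$ has no zero at $s=0$, it never has any.
This proves~(1).

\medskip

For~(2), we need three estimates.
First, $r_\pm$ is bounded by~\eqref{eq:r}, since $\max \kappa^2$ and $\max |(\kappa^2)'|$ are integrable in~$s$.

Second, by~\eqref{eq:P}, the minimum~$P_{\min}$ of~$P$ on~$S$ satisfies $\frac{d}{ds}P_{\min} \geq P_{\min}^2-o(1)$ almost everywhere.
This yields an inequality of Li--Yau type, \cf~\cite{LY}:
\begin{equation} \label{eq:LY}
r_\pm' \geq -o(1) \qquad \text{as } s \to \infty.
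\end{equation}

Third, consider the unstable field.
By the Anosov property, there are $a,b>0$ such that $g(t_2)-g(t_1) \geq 2a\ell-b$ at $s=0$, where $t_1 \leq t_2$ and $\ell$ is the length of the arc between these parameters.
Let $\Delta=g(t_2)-g(t_1)-a\ell$.
On compact time intervals, $g_s$ is bounded and $\ell$ does not increase, so $\Delta \to \infty$ uniformly as $t_2-t_1 \to \infty$.
Thus $\Delta$ attains its minimum over all the arcs.
At a negative minimum, we have $t_1<t_2$, $g'(t_1)=g'(t_2)=a$ and $g''(t_1) \leq 0 \leq g''(t_2)$.
Then $\Delta_s \geq -\max \kappa^2$ by~\eqref{eq:g}.
Therefore $\Delta \geq -b_1$ for all times, for some constant~$b_1$.

Apply this to the arc of length $L=2b_1/a$ ending at a given point.
The mean of~$r_+$ on this arc is at least~$a/2$.
By~\eqref{eq:LY}, we get $r_+ \geq a/2-o(1)$ at its final point.
In the same way, using the arc starting at the point and decreasing~$a$ if necessary, we get $r_- \leq -a/2+o(1)$.
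So $\Psi_s$ is a diffeomorphism for large~$s$.
Both $r_+$ and~$r_-$ then solve~\eqref{eq:riccati} with $\lambda=\lambda_s$.
Eliminating~$V\lambda$, we obtain
\[
k_{\lambda_s} \circ \Psi_s=r_+|r_-|+\frac{r_+ \, r_-'+|r_-| \, r_+'}{r_++|r_-|} \geq \frac{a^2}{4}-o(1). \qedhere
\]
\end{proof}

\begin{corollary} \label{coro:finsler}
Let $f$ be a transverse map for the geodesic flow of an Anosov Finsler metric~$F$, with $f \circ \iota=f$.
Whenever $\Psi_s$ is a diffeomorphism, we have $(\Psi_s)_*d\alpha_F=d\alpha_{F^s}$ for an Anosov Finsler metric~$F^s$ with the same marked length spectrum as~$F$.

For $f=\pi$, the metric~$F^s$ is defined for every $s \geq 0$, is continuous in~$(F,s)$, and $F^0=F$.
\end{corollary}

\begin{proof}
By uniqueness, $f_s \circ \iota=f_s$, so $\Psi_s$ commutes with~$\iota$.
It also preserves the orientation.
Thus Proposition~\ref{prop:crofton} provides~$F^s$, whose geodesic flow is conjugate to a time change of that of~$F$, hence is Anosov.
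The one-form $\Psi_s^*\alpha_{F^s}-\alpha_F$ is closed and odd under~$\iota$.
As $\iota$ is isotopic to the identity, it is exact.
So corresponding closed geodesics have the same length.
\end{proof}

\section{Gaussian smoothing of geodesic currents} \label{sec:smooth}

In this section, we deform to~$g_0$ the metrics whose thermostat lies in~$\CC$.

\medskip

Let $(F_p)_{p \in K}$ be a continuous family of Finsler metrics, with $K$ compact, whose thermostats satisfy $\lambda_p \in \CC$.
Let $\mu_p$ be the geodesic current defined by~$d\alpha_{F_p}$, and $\mu_{\rm hyp}$ that of~$g_0$.
For $(p,\tau) \in K \times [0,2]$, set
\[
(X,\mu)=
\begin{cases}
\big(X_{(1-\tau)\lambda_p}, \, \mu_p \big) & \text{if } \tau \leq 1, \\
\big(X_0, \, (2-\tau)\mu_p+(\tau-1)\mu_{\rm hyp} \big) & \text{if } \tau \geq 1.
\end{cases}
\]
By Lemma~\ref{lem:C}, these are reversible Anosov thermostats with a transverse invariant measure.
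The measure is smooth at $\tau=0$ and $\tau=2$, but may be singular in between.

We use two small parameters, first~$\eta$ and then~$\eps$.
All estimates are uniform in $p$, $\tau$ and $z \in S$.
The constants in~$O(\eta)$ are independent of $\eta$ and~$\eps$, while the other implicit constants may depend on~$\eta$.

\medskip

The functions $r_+$ and~$Xr_+$ of Lemma~\ref{lem:C} are continuous in~$(p,\tau,z)$, \cf~\eqref{eq:riccati}.
By mollifying in flow boxes and using partitions of unity, we find $r_1 \in C^\infty(S)$, continuous in~$(p,\tau)$, with $|r_1-r_+|<\eta$ and $|Xr_1-Xr_+|<\eta$.
By reversibility, $r_2=-r_1 \circ \iota$ approximates~$r_-$ in the same way.
Let $E_i=H+r_iV$.
Then $\iota_*E_1=-E_2$ and, by~\eqref{eq:bracket},
\begin{equation} \label{eq:XE}
[X,E_i] \equiv -r_iE_i+O(\eta) \mod X.
\end{equation}

For $a \in \R^2$, let $\psi_a$ be the time-one map of $a_1E_1+a_2E_2$.
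If $\gamma$ is a short piece of orbit of~$X$ passing near~$z$, there is a unique small $a=a^\gamma(z)$ such that $z \in \psi_a(\gamma)$.
Let $G_\eps(a)$ be proportional to $\chi(a)e^{-|a|^2/2\eps^2}$ and of integral one, where $\chi$ is a radial cutoff function with small support, equal to~$1$ near~$0$ and independent of~$\eps$.
Define
\[
\Omega_\eps=\int G_\eps(a^\gamma) \, da_1^\gamma \wedge da_2^\gamma \; d\mu(\gamma).
\]
This is a smooth closed two-form, continuous in~$(p,\tau,\eps)$.
It is odd under~$\iota$, which acts on the coordinates by $(a_1,a_2) \mapsto (-a_2,-a_1)$.
As a current, it is the average of the curves~$\psi_a(\gamma)$.
Therefore, if $\mu$ is given by a smooth form~$\Omega$, then
\begin{equation} \label{eq:ends}
\Omega_\eps=\int G_\eps(a) \, (\psi_a)_*\Omega \, da \; \xrightarrow[\eps \to 0]{C^\infty} \; \Omega.
\end{equation}

The kernel of $da^\gamma$ at~$z$ is spanned by $Y(z,a)=((\psi_a)_*X)(z)$, where $a=a^\gamma(z)$.
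Since $(z,a)$ determines~$\gamma$, we have $da_1^\gamma \wedge da_2^\gamma=\rho(z,a) \, i_{Y(z,a)}\vol$ for a smooth function $\rho>0$.
Let $\mu_z$ be the measure induced by~$\mu$ on the transverse disk $D=\{\psi_{-a}(z)\}$, in the coordinate~$a$.
Denote by $\langle \cdot \rangle$ the mean for the probability measure proportional to $G_\eps(a)\rho(z,a) \, d\mu_z(a)$.
Then
\begin{equation} \label{eq:Z}
\Omega_\eps=m \, i_Z\vol \qquad \text{with } m>0 \text{ and } Z(z)=\langle Y(z,\cdot) \rangle.
\end{equation}

\medskip

To study~$Z$, we need the local structure of~$\mu_z$.
Suppose that $\tau \leq 1$.
The weak foliations of~$X$ cut out two foliations on~$D$.
Let $L_1$ and~$L_2$ be the unstable and stable leaves through~$z$.
Two short arcs $I_1 \subset L_1$ and $I_2 \subset L_2$ near~$z$ determine a rectangle $[I_1,I_2] \subset D$ by the local product structure.

\begin{lemma} \label{lem:product}
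There are measures~$\nu_i$ on~$L_i$ and a constant~$C$ independent of~$\eta$ such that
\begin{enumerate}
\item $\nu_i(I) \leq C\nu_i(\tilde{I})$ for adjacent arcs $I,\tilde{I}$ of equal length close enough to~$z$;
\item $\mu_z([I_1,I_2])=(1+o(1)) \, \nu_1(I_1) \, \nu_2(I_2)$ uniformly as the arcs tend to~$z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be an orbit equivalence from~$X$ to $\bar{X}=X_{\lambda_p}$ given by structural stability.
It can be chosen continuously in~$(p,\tau)$ on each set of a finite compact cover.
Thus we may assume that the maps $h$ and~$h^{-1}$ are equicontinuous.
After sliding along the orbits, $h$ sends~$D$ near~$z$ to a smooth disk transverse to~$\bar{X}$.
It respects the two foliations and takes~$\mu_z$ to the smooth area~$|d\alpha_{F_p}|$.
Let $\nu_i$ be the pull-back of arclength on the image of~$L_i$.
The weak foliations of~$\bar{X}$ are~$C^1$, uniformly in~$p$.
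This gives~(2), after multiplying~$\nu_1$ by a constant.

Within a weak leaf, sliding along the orbits is smooth.
So for~(1) we may replace $I$ and~$\tilde{I}$ by adjacent strong unstable arcs whose lengths differ by a factor at most two.
Flow them forward by~$X$ until their union has a fixed small length.
By bounded distortion, both lengths are then bounded below.
By equicontinuity of $h$ and~$h^{-1}$, their images under~$h$, slid onto a strong unstable leaf of~$\bar{X}$, have lengths bounded above and below.
Flow these images back by~$\bar{X}$.
By bounded distortion again, $\nu_1(I)/\nu_1(\tilde{I})$ is bounded.
The stable case is symmetric.
\end{proof}

\begin{lemma} \label{lem:cov}
Let $\tau \in [0,2]$ and $B=\eps^{-2}\big(\Cov(a_i,a_j)\big)_{i,j}$, where the covariance refers to~$\langle \cdot \rangle$.
There is $c>0$ such that the following holds for all small~$\eta$ and all $\eps \leq \eps(\eta)$.
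We have $\mu_z(|a| \leq \eps) \geq \eps^N$ for some~$N$, $\langle |a|^n \rangle=O(\eps^n)$ for every~$n$, and
\begin{equation} \label{eq:cov}
|B| \leq 1/c, \qquad \sum_{i,j} |r_i| \, B_{ij} \, x_ix_j \geq c|x|^2 \quad \text{for every } x \in \R^2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\tau \leq 1$.
A small ball centered at~$z$ lies between two rectangles of comparable size.
By Lemma~\ref{lem:product}, doubling its radius multiplies its measure by a bounded factor.
Balls of a fixed radius have measure bounded above and below, by equicontinuity.
Hence $\mu_z(|a| \leq R\eps) \leq CR^{N_0} \mu_z(|a| \leq \eps)$ for $R \geq 1$ and some~$N_0$.
This gives the first two assertions.

Let $\DD$ be the set of measures on~$\R$ which give mass one to~$[-1,1]$ and satisfy the doubling inequality of Lemma~\ref{lem:product}.(1).
Its elements have no atoms, full support and uniformly polynomial growth.
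It is weakly compact and independent of~$\eta$.
Take any sequence of parameters~$(p,\tau,z)$ and let $\eps \to 0$.
After dilation by~$1/\eps$, the two foliations of~$D$ subconverge to linear foliations, whose directions are within~$O(\eta)$ of the axes.
By Lemma~\ref{lem:product}, the dilated measures, suitably normalized, subconverge to $A_*(\nu \otimes \tilde{\nu})$, where $\nu,\tilde{\nu} \in \DD$ and $A=\id+O(\eta)$ is linear.
By the polynomial growth, $B$ tends to the covariance matrix of the probability measure proportional to $e^{-|a|^2/2}A_*(\nu \otimes \tilde{\nu})$.
This matrix is continuous in~$(A,\nu,\tilde{\nu})$.
For $A=\id$, it is diagonal with positive entries.
As $\DD$ is compact and $|r_\pm|$ is bounded away from zero, \eqref{eq:cov} follows.

If $\tau \geq 1$, our probability measure is a convex combination of those given by $\mu_p$ and~$\mu_{\rm hyp}$, and the previous argument applies to each of them.
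The mass and moment bounds persist.
The covariance of a convex combination is at least the convex combination of the covariances, so $B$ is uniformly positive definite.
Since now $|r_i|=1+O(\eta)$, we obtain~\eqref{eq:cov} again.
\end{proof}

\begin{proposition} \label{prop:smooth}
For small~$\eta$ and $\eps \leq \eps(\eta)$, the vector field~$Z$ is Anosov and the map $\Phi=d\pi(Z)/|d\pi(Z)|$ is a diffeomorphism of~$S$.
Furthermore, $\Phi_*\Omega_\eps=d\alpha_F$ for an Anosov Finsler metric $F=F_{p,\tau,\eps}$, which is continuous in~$(p,\tau,\eps)$.
\end{proposition}

\begin{proof}
We have $Y=X+\sum_i a_i[X,E_i]+R(z,a)$, where $R$ is smooth and vanishes to second order at $a=0$.
Thus,
\[
Z=X+\sum_i \langle a_i \rangle [X,E_i]+\langle R \rangle=X+O(\eps).
\]
We differentiate the means by writing them as integrals over~$\gamma$, for the measure~$\mu$, which does not depend on~$z$.
Since $E_ja_i^\gamma=\delta_{ij}+O(|a|)$, the logarithmic derivative along~$E_j$ of the weight $e^{-|a^\gamma|^2/2\eps^2}\rho$ is
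\[
\Lambda_j=-a_j/\eps^2+O(1+|a|^2/\eps^2).
\]
The derivative of~$\chi$ only contributes exponentially small terms, because $\mu_z(|a| \leq \eps) \geq \eps^N$.
Up to such terms, $E_j\langle u \rangle=\langle E_ju \rangle+\Cov(u,\Lambda_j)$ for every smooth function $u(z,a^\gamma(z))$.
With the moment bounds, this yields
\[
E_j\langle a_i \rangle=\delta_{ij}-B_{ij}+O(\eps) \qquad \text{and} \qquad [\langle R \rangle,E_j]=O(\eps).
\]
Therefore,
\[
[Z,E_j]=[X,E_j]-\sum_i \big(E_j\langle a_i \rangle \big) [X,E_i]+O(\eps)=\sum_i B_{ij} \, [X,E_i]+O(\eps).
\]
Write the elements of $TS/\R Z$ as $x_1E_1+x_2E_2$.
By~\eqref{eq:XE}, the linearized flow of~$Z$ is
\[
\dot{x}_i=r_i\sum_j B_{ij}x_j+\big(O(\eta)+O(\eps)\big)|x|.
\]
Since $r_1>0>r_2$, the inequality~\eqref{eq:cov} shows that $Q=x_1^2-x_2^2$ satisfies $\dot{Q} \geq c|x|^2$.
Hence $Z$ is Anosov.

The vector~$V$ is proportional to $E_1-E_2$, so $Q(V)=0$.
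If $[Z,V]$ were a combination of $Z$ and~$V$ at some point, then $\dot{Q}(V)$ would vanish there.
Thus, $d\pi([V,Z])$ is never parallel to~$d\pi(Z)$.
This means that the fiber-preserving map~$\Phi$ is a local diffeomorphism.
It is $C^0$-close to the identity, so it is an orientation-preserving diffeomorphism.
It commutes with~$\iota$ and takes~$Z$ to a positive multiple of a thermostat.
We conclude by~\eqref{eq:Z} and Proposition~\ref{prop:crofton}.
\end{proof}

\section{Deforming Anosov Finsler surfaces}

We can now prove the three theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $\mathcal{A}$ be the space of Anosov Finsler metrics and $(F_p)_{p \in K}$ be a continuous family in~$\mathcal{A}$, where $K$ is a sphere of any dimension.
By Corollary~\ref{coro:finsler} and Theorem~\ref{theo:jacobi}, the curvature flow deforms it within~$\mathcal{A}$ to a family whose thermostats lie in~$\CC$.
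We still denote this family by~$(F_p)$.

Fix $\eta$ and $\eps_0=\eps(\eta)$ as in Proposition~\ref{prop:smooth}.
By~\eqref{eq:ends}, the metrics~$F_{p,\tau,\eps}$ extend continuously to $\eps=0$ for $\tau \in \{0,2\}$, with $F_{p,0,0}=F_p$ and $F_{p,2,0}=g_0$.
Let $(\tau,\eps)$ run along the broken line
\[
(0,0) \to (0,\eps_0) \to (2,\eps_0) \to (2,0).
\]
This is a homotopy in~$\mathcal{A}$ from $(F_p)$ to the constant family~$g_0$.
So $\mathcal{A}$ is weakly contractible.

Now, $\mathcal{A}$ is open in the Fr\'echet space of $\iota$-invariant smooth functions on~$S$.
It is thus an absolute neighborhood retract, and is contractible by~\cite{Pa}.
A contractible absolute neighborhood retract is an absolute retract, and strongly deformation retracts to each of its points.
\end{proof}

\begin{remark} \label{rem:nonor}
If $M$ is not orientable, we work on its orientation cover.
The deck involution commutes with~$\iota$ and takes $(X_0,H,V)$ to~$(X_0,-H,-V)$.
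Choose~$r_1$ invariant under it, by averaging.
It then conjugates $\psi_a$ to~$\psi_{-a}$, and every step above is equivariant.
Hence Theorem~\ref{theo:main} also holds in this case.
\end{remark}

For the other two theorems, we use the following known result.
If two smooth contact Anosov flows on~$S$ are related by a H\"older orbit equivalence preserving the periods, then the same correspondence of orbits is realized by a smooth conjugacy.
This combines the Liv\v{s}ic theorem with~\cite{FO} and~\cite{LM}.
The orbit equivalences given by structural stability can be taken to be H\"older.

We also need to average two families of curves.

\begin{lemma} \label{lem:average}
Let $\lambda,\bar{\lambda} \in \CC$ be small enough in the uniform norm.
Suppose that the identification of their orbit spaces is induced by a diffeomorphism of~$S$.
For corresponding curves $c$ and~$\bar{c}$ in~$\HH$, with signed distance functions $\delta$ and~$\bar{\delta}$, and for $\tau \in [0,1]$, let
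\[
c_\tau=\{ (1-\tau)\delta+\tau\bar{\delta}=0 \}.
\]
Then the $c_\tau$ are the curves of a continuous family of transverse maps~$f^\tau$ for~$X_\lambda$, with $f^0=\pi$.
If both thermostats are reversible, then $f^\tau \circ \iota=f^\tau$.
\end{lemma}

\begin{proof}
The curves $c$ and~$\bar{c}$ have small curvature, so they are $C^1$-close to the geodesic with the same endpoints.
The functions $\delta$ and~$\bar{\delta}$ are smooth, and their gradients are almost equal near this geodesic.
Thus $c_\tau$ is a normal graph over~$c$.
For $z$ tangent to~$c$, let $f^\tau(z)$ be the point of~$c_\tau$ above~$\pi(z)$.
It depends smoothly on~$(z,\tau)$, and is $\iota$-invariant in the reversible case.

Consider a variation in the strong unstable or stable direction.
The normal variations $J$ and~$\bar{J}$ of $c$ and~$\bar{c}$ do not vanish, by Lemma~\ref{lem:C}.
They have the same sign, since the two curves share their moving endpoint.
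The variations of $\delta$ and~$\bar{\delta}$ at a point are $-J$ and~$-\bar{J}$, evaluated at its projections to $c$ and~$\bar{c}$.
Hence the normal variation of~$c_\tau$ is a positive multiple of $(1-\tau)J+\tau\bar{J} \neq 0$, and $f^\tau$ is transverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:iso}]
Let $F$ and~$\bar{F}$ be the two metrics.
After applying the curvature flow, which preserves the marked length spectrum, we may assume that their thermostats lie in~$\CC$ and are small.
The identification of their orbit spaces preserves the periods.
So it is induced by a smooth conjugacy, which takes $\alpha_F$ to~$\alpha_{\bar{F}}$.

Apply the curvature flow to the family~$f^\tau$ of Lemma~\ref{lem:average}.
For large~$s$, Theorem~\ref{theo:jacobi}.(2) and Corollary~\ref{coro:finsler} yield a path of Anosov Finsler metrics, indexed by~$\tau$, with the marked length spectrum of~$F$.
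As the curvature flow does not depend on the parametrization of the curves, the ends of this path are the metrics $F^s$ and~$\bar{F}^s$ obtained from the projection~$\pi$.
These are joined to $F$ and~$\bar{F}$ by Corollary~\ref{coro:finsler}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:real}]
The condition on the periods is invariant under the diffeomorphisms of~$S$, because $\pi_1(M)$ is the quotient of~$\pi_1(S)$ by its center.
It is necessary, since an Anosov Finsler metric has a single closed geodesic in each nontrivial free homotopy class.

Conversely, let $R$ be the Anosov Reeb field of a contact form~$\vartheta$, satisfying the condition.
By~\cite{Gh}, it is orbit equivalent to a finite cover of~$X_0$, and so to~$X_0$ by comparing Euler numbers, as in the proof of~\cite[Theorem~3.6]{CS}.
By~\cite[Corollary~8]{BM}, an orbit equivalence between smooth Anosov flows with orientable weak bundles can be approximated by a diffeomorphism which takes the weak bundles of the first flow arbitrarily close to those of the second.
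We may therefore assume that $\pi$ is a transverse map for~$R$.
After conjugating by~$\Psi_s$ for large~$s$, we may even assume that $R$ is a positive multiple of~$X_\lambda$, with $\lambda \in \CC$ small.

The Reeb field~$-\iota_*R$ is a positive multiple of~$X_{\bar{\lambda}}$, where $\bar{\lambda}=-\lambda \circ \iota$ also lies in~$\CC$.
By assumption, corresponding closed orbits of the two fields have the same period, so Lemma~\ref{lem:average} applies.
The family of curves~$c_{1/2}$ is invariant under reversal of orientation, and remains so under the curvature flow.
By Theorem~\ref{theo:jacobi}.(2), after a last conjugation, $R$ is a positive multiple of a reversible thermostat~$X$.

Write $d\vartheta=m \, i_X\vol$.
The form $-\iota^*d\vartheta=(m \circ \iota) \, i_X\vol$ is also closed, so $(m \circ \iota)/m$ is a positive first integral.
By transitivity it is constant, hence equal to~$1$.
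Proposition~\ref{prop:crofton} gives a Finsler metric~$F$ such that $\vartheta \mp \alpha_F$ is closed.
The sum of a closed orbit and its reverse is null-homologous, and both orbits have the same period and the same $F$-length.
Integrating $\vartheta \mp \alpha_F$ over this sum, we find that $d\vartheta=d\alpha_F$ and that the period equals the $F$-length.
By the smooth Liv\v{s}ic theorem, the flow of~$R$ is smoothly conjugate to the geodesic flow of~$F$.
\end{proof}

\end{document}
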